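\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{cor}{Corollary}
\numberwithin{cor}{section}
\newtheorem{lem}{Lemma}
\numberwithin{lem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{\bf Asymptotic Exactness of Debye-H\"uckel Theory\\ for Quantum Coulomb Matter at Low Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study electrons and nuclei with the unmodified Coulomb interaction, in the thermodynamic limit and at a fixed positive temperature. We show that, as the density $\rho$ tends to zero, the first correction to the ideal gas free energy is the Debye-H\"uckel term of order $\rho^{3/2}$, with a remainder $O(\rho^{2-\delta})$ for every $\delta>0$. On the scale of the Debye length the charge correlations converge weakly to the Debye screening cloud.
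\end{abstract}

\section{Introduction}

The limiting law of Debye and H\"uckel \cite{DH} says that the free energy of a dilute system of charges differs from that of an ideal gas by a term proportional to $\rho^{3/2}$, where $\rho$ is the density. It has been in use for a century, for ionized gases as well as for electrolytes. For an ionized gas it is necessarily a statement about quantum mechanics, because classical point charges of both signs collapse. The purpose of this paper is to derive it from the many-body Schr\"odinger operator for electrons and nuclei.

The thermodynamic functions of this system exist by the work of Lieb and Lebowitz \cite{LL}. Lebowitz and Pe\~na \cite{LP} showed that it becomes an ideal mixture of electrons and nuclei when $\rho\to0$ at fixed temperature. If the temperature tends to zero too, ideal gases of atoms and molecules can appear \cite{Fe,CLY,GS}. The corrections to ideal behavior have been computed to several orders by resummed perturbation theory \cite{MW,Eb,AP}, but without control of the remainders; see the review \cite{BM}.

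Rigorous results on Debye-H\"uckel theory concern other models. For classical charges with short range stabilizing forces, screening was proved in \cite{BF,Im}, and Kennedy \cite{Ke} derived the Debye-H\"uckel thermodynamics in the charge symmetric case. Recent work on the classical two-dimensional plasma is in \cite{BL}. Closest to our problem is the paper of Fontaine \cite{Fo}, who treats charge symmetric quantum systems with Boltzmann statistics in a combined classical and mean field limit. For quantum jellium at high density and temperature, Seiringer \cite{Se} obtained the exchange term, which in that regime precedes the Debye-H\"uckel term. We know of no earlier proof of the $\rho^{3/2}$ law for real matter, which has no charge symmetry and no short distance cutoff, and is stable only because of the Pauli principle.

It is useful to recall first the heuristic argument. In a weak potential $\psi$ the density of a species with charge $e_s$ changes from $\rho_s$ to about $\rho_s(1-e_s\psi/T)$. By Poisson's equation, a charge $e$ at the origin is therefore surrounded by the cloud
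\begin{equation}\label{kappa}
-e\,\frac{\kappa^2\exp(-\kappa|x|)}{4\pi|x|},\qquad
\kappa^2=\kappa(\boldsymbol\rho)^2=\frac{4\pi}{T}\sum_s e_s^2\rho_s .
\end{equation}
The potential of the cloud at the origin is $-e\kappa$, so the Coulomb energy per volume is $-T\kappa^3/8\pi$. Integration over the coupling constant gives the contribution $-T\kappa^3/12\pi$ to the free energy. This is purely a correlation effect: the mean field of a neutral homogeneous system vanishes.

We turn to the precise setting. There are finitely many species $s$, with masses $m_s>0$, nonzero integer charges $e_s$ of both signs, and $g_s$ spin states. The negative species are fermions, and each positive species may obey either statistics. We put $\hbar=k_{\rm B}=1$. If particle $i$ belongs to the species $s_i$ we write $q_i=e_{s_i}$. The Hamiltonian is
\begin{equation}\label{ham}
H=\sum_i\frac{p_i^2}{2m_{s_i}}+U,\qquad U=\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|},
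\end{equation}
with $p=-{\rm i}\nabla$ and Dirichlet conditions in a cube $\Lambda$ of side $L$. It acts on the tensor product of the Fock spaces over $L^2(\Lambda;\mathbb C^{g_s})$. With $N_s$ the number operators, the partition function and the pressure are
\begin{equation}
\Xi_\Lambda=\tr\exp\Big[-\Big(H-\sum_s\mu_sN_s\Big)/T\Big],\qquad
P(\boldsymbol\mu)=\lim_{L\to\infty}\frac{T\ln\Xi_\Lambda}{|\Lambda|}.
\end{equation}
A vector $\boldsymbol\rho=(\rho_s)$ with positive entries is called {\it neutral} if $\sum_se_s\rho_s=0$, and we write $\rho=\sum_s\rho_s$. We take from \cite{LL} that the limit $P$ exists, and that the canonical free energy per volume exists for neutral $\boldsymbol\rho$ and satisfies
\begin{equation}\label{legendre}
f(\boldsymbol\rho)=\sup_{\boldsymbol\mu}\{\boldsymbol\mu\cdot\boldsymbol\rho-P(\boldsymbol\mu)\}.
\end{equation}
The {\it activities} $\mathbf z=(z_s)$ are
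\begin{equation}
z_s=g_s\lambda_s^{-3}\exp(\mu_s/T),\qquad \lambda_s=(2\pi/m_sT)^{1/2},\qquad z=\sum_sz_s .
\end{equation}
The pressure does not change if a multiple of $(e_s)$ is added to $\boldsymbol\mu$ \cite{LL}, so it is no restriction to take $\mathbf z$ neutral.

Our results are the following.

\begin{thm}[The Debye-H\"uckel limiting law]\label{main}
Fix $T>0$ and $\delta>0$. There is a constant $C$ such that, for all neutral $\mathbf z$ with $z$ sufficiently small,
\begin{equation}\label{mainP}
-Cz^2|\ln z|^{3/2}\leq \frac{P(\boldsymbol\mu)}{T}-z-\frac{\kappa(\mathbf z)^3}{12\pi}\leq Cz^{2-\delta},
\end{equation}
and, for all neutral $\boldsymbol\rho$ with $\rho$ sufficiently small,
\begin{equation}\label{mainf}
-C\rho^{2-\delta}\leq\frac{f(\boldsymbol\rho)}{T}-\sum_s\rho_s\Big(\ln\frac{\rho_s\lambda_s^3}{g_s}-1\Big)+\frac{\kappa(\boldsymbol\rho)^3}{12\pi}\leq C\rho^2|\ln\rho|^{3/2}.
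\end{equation}
\end{thm}

The next terms of the formal expansions have the orders $\rho^2\ln\rho$ and $\rho^2$, so the exponent $2$ is expected to be the best possible.

\begin{thm}[Coulomb energy and screening cloud]\label{cloud}
Let $T$, $\delta$ and $\mathbf z$ be as in Theorem \ref{main}, let $\kappa=\kappa(\mathbf z)$, and let $\langle\cdot\rangle_\Lambda$ be the grand canonical Gibbs state. Fix a real, even function $w$ whose Fourier transform is in $C_0^\infty(\R^3)$. Then, up to terms that vanish as $L\to\infty$,
\begin{align}
|\Lambda|^{-1}\langle N_s\rangle_\Lambda&=z_s+O(z^{3/2-\delta}),\label{dens}\\
|\Lambda|^{-1}\langle U\rangle_\Lambda&=-\frac{T\kappa^3}{8\pi}+O(z^{7/4-\delta}),\label{energy}\\
\frac{\big\langle\sum_{i\neq j}q_iq_j\,w(\kappa(x_i-x_j))\big\rangle_\Lambda}{|\Lambda|\sum_se_s^2z_s}&=-I(w)+O(z^{1/4-\delta}),\label{corr}
\end{align}
where $I(w)=\int w(y)\,(4\pi|y|)^{-1}\exp(-|y|)\,dy$.
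\end{thm}

The plan of the proof has parallels in the work of Hauksson and Yngvason \cite{HY} on magnetic Thomas-Fermi theory at positive temperature. They enclose the quantum pressure between two classical expressions. For the upper bound the interaction is replaced by a one-body potential, and singular remainders are controlled by the Lieb-Thirring inequality. For the lower bound, convexity is combined with compactly supported coherent states. As it stands this scheme yields a mean field theory. To reach the correlation term we let the one-body potential be random, and we apply the coherent state inequality to all particles at once, with a correlated classical distribution.

The paper is organized as follows. Section 2 estimates the classical pressure in the random potential. Section 3 removes the Coulomb singularity at the expense of kinetic energy at high momenta only. In Section 4 we construct classical configurations in which each charge is screened by those chosen after it. Section 5 compares the quantum system with these two classical ones, and Section 6 completes the proofs.

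Replacing $m_s,e_s,\mu_s$ by $m_sT,\,e_s/\sqrt T,\,\mu_s/T$, we assume from now on that $T=1$. Our estimates do not use that the charges are integers. We put $\bar e=\max_s|e_s|$ and $\hat u(p)=\int u(x)\exp(-{\rm i}p\cdot x)dx$. Constants $C,c>0$ may depend on the species, on $\delta$ and on $w$, but not on the activities, densities, volume or particle number. They are locally uniform in the nonzero charges. Note that $cz\leq\kappa(\mathbf z)^2\leq Cz$.

\section{The sine-Gordon pressure functional}

In this section $\kappa=\kappa(\mathbf z)$, and $\mathbf z$ need not be neutral. Let $1_r$ be the characteristic function of the ball of radius $r$ about the origin. The formula of Fefferman and de la Llave \cite{FL} reads
\begin{equation}\label{FL}
\frac1{|x|}=\frac1\pi\int_0^\infty 1_r*1_r(x)\,\frac{dr}{r^5}.
\end{equation}
As in \cite{Se} we split the integral, and we denote by $V(x)$ the contribution of $r\geq1/2$. This is a Lipschitz function. Both $V$ and $|x|^{-1}-V$ are nonnegative and positive definite, and the latter vanishes for $|x|\geq1$. Hence
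\begin{equation}\label{Vbounds}
0\leq V(x)\leq\min\{8/3,|x|^{-1}\},\qquad
\max\{0,4\pi p^{-2}-2\pi\}\leq\hat V(p)\leq4\pi p^{-2}.
\end{equation}
For the sake of Theorem \ref{cloud} we consider more generally
\begin{equation}
V_\eps=V+\eps w_\kappa,\qquad w_\kappa(x)=\kappa w(\kappa x).
\end{equation}
The function $\hat w_\kappa$ is bounded by $C\kappa^{-2}$ and supported in $|p|\leq C\kappa$. By (\ref{Vbounds}) there is thus an $\eps_0\in(0,1]$ such that $\hat V_\eps\geq0$ for $|\eps|\leq\eps_0$ and $z$ small. We assume these conditions.

Let $\phi$ be the continuous centered Gaussian field with covariance $V_\eps(x-y)$, and let $\E_\phi$ be its expectation. Colons around $\exp({\rm i}e_s\phi)$ or $\cos e_s\phi$ indicate multiplication by the bounded factor $\exp(e_s^2V_\eps(0)/2)$. The sine-Gordon transformation (cf.\ \cite{BM}) is the Gaussian identity
\begin{equation}\label{SG}
\exp\Big(-\sum_{i<j}q_iq_jV_\eps(x_i-x_j)\Big)=\E_\phi\prod_i\wick{\exp({\rm i}q_i\phi(x_i))}.
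\end{equation}
We define
\begin{equation}
F(\phi)=\sum_sz_s\int_\Lambda\wick{\cos e_s\phi(x)}\,dx .
\end{equation}
This is the real part of the integrated pressure of a classical ideal gas in the potential $-{\rm i}\phi$.

\begin{lem}[Bound for the sine-Gordon pressure]\label{LSG}
For all $\Lambda$,
\begin{equation}
\frac{\ln\E_\phi\exp F}{|\Lambda|}\leq z+\frac{\kappa^3}{12\pi}+\eps\frac{\kappa^3}{8\pi}I(w)+C(\eps^2z^{3/2}+z^2).
\end{equation}
\end{lem}

\begin{proof}
We use a complex translation of the field, a device due to McBryan and Spencer \cite{MS}; compare also \cite{Ke,Fo}. For $0<\tau\leq1$ let $\langle\cdot\rangle_\tau$ be the Gaussian expectation reweighted by $\exp(\tau F)$. Then
\begin{equation}\label{interp}
\ln\E_\phi\exp F=\int_0^1\sum_sz_s\int_\Lambda\langle\wick{\cos e_s\phi(x)}\rangle_\tau\,dx\,d\tau .
\end{equation}
Put $k=\tau^{1/2}\kappa$ and
\[
n(y)=\frac{k^2\exp(-k|y|)}{4\pi|y|},\qquad a=V_\eps-V_\eps*n,\qquad
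J=(n,V_\eps*n)+\frac{k^2}{4\pi}\|a\|_2^2 .
\]
Since $\int n=1$, the norms $\|a\|_\infty$ and $\|a\|_4$ are bounded by (\ref{Vbounds}). From $\hat n=k^2/(p^2+k^2)$ and $0\leq\hat V_\eps\leq4\pi p^{-2}+\eps\hat w_\kappa$ we get
\begin{align}
J&=\int\frac{k^4\hat V_\eps+(k^2/4\pi)|p|^4\hat V_\eps^2}{(p^2+k^2)^2}\frac{dp}{(2\pi)^3}\nonumber\\
&\leq k+\eps\int\hat w_\kappa(p)\frac{k^4+2k^2p^2}{(p^2+k^2)^2}\frac{dp}{(2\pi)^3}+C\eps^2\kappa .\label{J}
\end{align}
In particular, both terms in the definition of $J$ lie between $0$ and $C\kappa$.

Fix $s$ and $x$. We have
\begin{multline}\label{shift}
\E_\phi\big[\wick{\exp({\rm i}e_s\phi(x))}\,G(\phi)\big]\\
=\exp\big(\tfrac12e_s^2(n,V_\eps*n)\big)\,\E_\phi\big[\exp({\rm i}e_s\,n*\phi(x))\,G\big(\phi+{\rm i}e_sa(\cdot-x)\big)\big]
\end{multline}
if $G(\phi)=\exp({\rm i}\sum_jb_j\phi(y_j))$ with real $b_j$, as one sees by computing both sides. By expansion of the exponential, (\ref{shift}) holds also for $G=\exp(\tau F)$. We take absolute values and use ${\rm Re}\cos(\alpha+{\rm i}\beta)=\cos\alpha\cosh\beta$. This gives
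\begin{equation}\label{MSbound}
|\langle\wick{\cos e_s\phi(x)}\rangle_\tau|\leq\exp\big(\tfrac12e_s^2(n,V_\eps*n)\big)\,\langle\exp X\rangle_\tau
\end{equation}
with
\[
X=\tau\sum_{s'}z_{s'}\int_\Lambda\big[\cosh(e_se_{s'}a(y-x))-1\big]\,\wick{\cos e_{s'}\phi(y)}\,dy .
\]
Let $X_0$ be the same expression with $\wick{\cos e_{s'}\phi(y)}$ replaced by $1$. The bounds on $\|a\|_\infty$ and $\|a\|_4$ give
\[
0\leq X_0\leq\frac{e_s^2}2\,\frac{k^2}{4\pi}\|a\|_2^2+Cz\leq C\kappa,\qquad |X|\leq CX_0 .
\]
So the left side of (\ref{MSbound}) is at most $1+C\kappa$, for all $s$ and $x$. We insert this information into $X$ and obtain $\langle X\rangle_\tau\leq(1+C\kappa)X_0$, whence $\langle\exp X\rangle_\tau\leq1+X_0+Cz$. A second application of (\ref{MSbound}) yields
\[
\langle\wick{\cos e_s\phi(x)}\rangle_\tau\leq1+\tfrac12e_s^2J+Cz .
\]
The integral over $\tau$ of the fraction in (\ref{J}) is $\kappa^2/(p^2+\kappa^2)$, and hence
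\[
\int_0^1J\,d\tau\leq\tfrac23\kappa+\eps\kappa I(w)+C\eps^2\kappa .
\]
The lemma follows from (\ref{interp}) and $\sum_se_s^2z_s=\kappa^2/4\pi$.
\end{proof}

\section{The Coulomb singularity}

We next estimate the part $|x|^{-1}-V$ of the interaction. Let $D(x)$ be the distance from $x$ to the nearest positive particle, with $D=\infty$ if there is none. The first lemma is a short range variant of Baxter's inequality \cite{Ba}.

\begin{lem}[Electrostatic bound]\label{Lel}
With $c_0=16\bar e^2/3$,
\begin{equation}
U\geq\sum_{i<j}q_iq_jV(x_i-x_j)-c_0\sum_{i:\,q_i<0}\frac{1\{D(x_i)<1\}}{D(x_i)} .
\end{equation}
\end{lem}

\begin{proof}
By (\ref{FL}), the difference between $U$ and the first sum is the integral, with the measure $\pi^{-1}r^{-5}dr\,dy$ on $r<1/2$, of $\sum q_iq_j$ taken over the pairs in the ball $B(y,r)$. This sum is nonnegative unless the ball contains charges of both signs. In that case let $Q$ be the total charge in the ball and $N_-\geq1$ the number of negative particles in it. Then $\sum q_i^2\leq\bar e(Q+2\bar eN_-)$, so the sum over pairs is
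\[
\tfrac12\Big(Q^2-\sum q_i^2\Big)\geq-\tfrac18\bar e^2-\bar e^2N_-\geq-2\bar e^2N_- .
\]
A ball that contains $x_i$ and a positive particle has $2r\geq D(x_i)$. Thus a negative particle contributes only if $D(x_i)<1$, and then at least $-2\bar e^2\int_{D(x_i)/2}^\infty\frac43r^{-2}dr=-c_0/D(x_i)$.
\end{proof}

Giving up a fixed fraction of the kinetic energy to control the last term would change the pressure by an amount of order $z$, which is too much. The next lemma shows that the high momenta suffice, provided we pay a price for particles with a close neighbor.

Fix a real, even $j\in C_0^\infty(\R^3)$, supported in the unit ball, with $j(0)=1$ and $\hat\jmath\geq0$. For $K,\ell\geq1$ let $S(p)$ be the convolution of $1_{2K}$ with the probability density $(2\pi)^{-3}\ell^3\hat\jmath(\ell p)$. The integral kernel of the operator $S(p)$ vanishes for $|x-y|>\ell$. Moreover, for every $m$,
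\begin{equation}\label{Sprop}
0\leq S\leq1,\qquad |p|S(p)\leq CK,\qquad 1-S(p)\leq C_m\ell^{-m}\ \text{ if }|p|\leq K .
\end{equation}
Put $h(p)=p^2(1-S(p))^2$ and, for $0<\theta\leq1$,
\begin{equation}
t_s(p)=\frac{p^2}{2m_s}-8\theta\,1\{e_s<0\}\,h(p).
\end{equation}
Let $M$ be the number of particles that have another particle at a distance less than $\ell+2$.

\begin{lem}[Removal of the singularity]\label{Lsing}
With $\zeta=C_1(\theta K^2+\theta^{-3/2})$, where $C_1$ is independent of $\theta,K,\ell$, we have the form inequality
\begin{equation}
H\geq\sum_it_{s_i}(p_i)+\sum_{i<j}q_iq_jV(x_i-x_j)-\zeta M .
\end{equation}
Here wave functions are extended by zero outside $\Lambda$.
\end{lem}

\begin{proof}
We consider one negative species and freeze the variables of all other species. Let $\gamma$, with $0\leq\gamma\leq1$, be the one-particle density matrix of the resulting normalized wave function.

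Call a positive particle {\it isolated} if no other positive particle is at a distance less than $2$. Let $M'$ be the number of the remaining positive particles; clearly $M'\leq M$. We have $c_01\{D<1\}/D\leq U_1+U_2$, where $U_1(x)$ and $U_2(x)$ are the maxima of $c_01\{|x-R|<1\}/|x-R|$ over the positions $R$ of the isolated and of the remaining positive particles, respectively.

The unit balls around the isolated particles are disjoint. On a unit ball $B$ with center $R$, Hardy's inequality gives $\|u/|x-R|\|_{L^2(B)}\leq C\|u\|_{H^1(B)}$. By the Schwarz inequality, therefore, $U_1\leq\theta p^2+C\theta^{-1}$. For $U_2$ we use $\int U_2^{5/2}\leq CM'$ and the Lieb-Thirring inequality \cite{LT},
\[
\tr U_2\gamma'\leq\theta\tr p^2\gamma'+C\theta^{-3/2}\int U_2^{5/2}\qquad(0\leq\gamma'\leq1).
\]
We apply both bounds to $\gamma'=\chi\gamma\chi$ with $\chi=\min\{1,(2-D)_+\}$. Since $\chi=1$ on the supports of $U_1$ and $U_2$,
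\begin{equation}\label{U12}
\tr(U_1+U_2)\gamma\leq2\theta\tr\chi p^2\chi\gamma+C\theta^{-1}\tr\chi^2\gamma+C\theta^{-3/2}M' .
\end{equation}
Now write $u=(1-S(p))u+S(p)u$. On the set $\{D<2\}$ the function $S(p)u$ depends only on the values of $u$ in $\{D<\ell+2\}$. Using $|\nabla\chi|\leq1$ and (\ref{Sprop}) we find
\[
\|\nabla(\chi u)\|_2^2\leq2\int_{D<2}\big(|\nabla u|^2+|u|^2\big)\leq4(u,h(p)u)+CK^2\int_{D<\ell+2}|u|^2 .
\]
The number of negative particles in $\{D<\ell+2\}$ is at most $M$. We insert the last estimate into (\ref{U12}), integrate over the frozen variables, sum over the negative species and apply Lemma \ref{Lel}.
\end{proof}

\section{Screened configurations}

In this section $\boldsymbol\rho$ is neutral, $\rho$ is small and $\kappa=\kappa(\boldsymbol\rho)$. We put
\[
\alpha_s=\rho_s/\rho,\qquad v=\sum_s\alpha_se_s^2,\qquad v_3=\sum_s\alpha_se_s^3,
\]
so that $\sum_s\alpha_se_s=0$ and $\kappa^2=4\pi\rho v$. Let $\Lambda'$ be a cube of volume $\Omega=N/\rho$. Let $d\geq\max\{1,8\bar e^2\}$, and assume that $\eta:=\frac{4\pi}3\rho d^3\leq1/6$.

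We shall construct random positions $x_1,\dots,x_N\in\Lambda'$, with mutual distances $r_{jk}\geq d$, and random species $s_1,\dots,s_N$. Their joint density with respect to Lebesgue and counting measure is denoted by $\nu$. The construction is sequential, and may be regarded as a discrete relative of the use of adapted drifts in \cite{BD}.

The positions are chosen first: $x_k$ is uniformly distributed on the set of points of $\Lambda'$ that have distance at least $d$ from $x_1,\dots,x_{k-1}$.

\begin{lem}[Distribution of the positions]\label{Lpos}
\ \\
(i) The joint density of any $m$ of the positions is at most $((1-\eta)\Omega)^{-m}$.\\
(ii) For $j<k$ the joint density of $(x_j,x_k)$ is at least $(1-6\eta)\Omega^{-2}$ on the set $\{(x,y)\in\Lambda'\times\Lambda':|x-y|\geq d\}$.
\end{lem}

\begin{proof}
Given the earlier positions, the density of $x_k$ at $y\in\Lambda'$ lies between $\Omega^{-1}(1-\sum_{i<k}1\{|y-x_i|<d\})$ and $((1-\eta)\Omega)^{-1}$. The upper bound gives (i). The lower bound and (i) show that each $x_j$ has density at least $(1-2\eta)/\Omega$. If $\Phi\geq0$ is supported in the set in (ii), then
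\[
\E\Phi(x_j,x_k)\geq\frac1\Omega\int\E\Big[\Phi(x_j,y)\Big(1-\sum_{i<k,\,i\neq j}1\{|y-x_i|<d\}\Big)\Big]dy .
\]
By (i) the sum over $i$ contributes at most $4\eta\Omega^{-2}\iint\Phi$ in absolute value, and (ii) follows.
\end{proof}

We now fix the positions and choose the species one after the other. Expectations with the positions fixed are denoted by $\E'$. Particle $j$ will be screened by the particles $k>j$, so we define, for $j<k$,
\begin{equation}
\kappa_j=\kappa\Big(1-\frac{j-1}N\Big)^{1/2},\qquad Y_j(x)=\frac{\exp(-\kappa_j|x|)}{|x|},\qquad a_{jk}=Y_j(x_k-x_j).
\end{equation}
Note that $0\leq a_{jk}\leq1/d$. We also put
\[
b_{jk}=b_{kj}=a_{jk}/r_{jk},\qquad A_k=\sum_{j<k}a_{jk}^2,\qquad B_k=\sum_{j\neq k}b_{jk}.
\]
Then $a_{jk}^2\leq b_{jk}$ and $A_k\leq B_k$.

Start with $\psi_k^0=0$ for all $k$. At step $j$, put $\psi_j=\psi_j^{j-1}$ and choose
\begin{equation}\label{choice}
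s_j=s\quad\text{with probability}\quad\alpha_s(1-e_s\psi_j).
\end{equation}
Then put $\xi_j=q_j+v\psi_j$ and update the potentials at the sites $k>j$ by
\begin{equation}\label{update}
\psi_k^j=\psi_k^{j-1}+\chi_{jk}a_{jk}\xi_j,\qquad\chi_{jk}=1\{|\psi_k^{j-1}|\leq1/(4\bar e)\}.
\end{equation}
Since $d\geq8\bar e^2$, induction shows that $|\psi_k^j|\leq1/(2\bar e)$ and $|\xi_j|\leq2\bar e$. The numbers in (\ref{choice}) are thus positive, and they add up to $1$ by neutrality.

Both $\psi_j$ and $\chi_{jk}$ are determined by $s_1,\dots,s_{j-1}$. Given these, $\xi_j$ has mean zero and variance
\begin{equation}\label{condvar}
v-v_3\psi_j-v^2\psi_j^2 .
\end{equation}
Hence $j\mapsto\psi_k^j$ is a martingale with mean zero. In particular, $s_k=s$ with probability exactly $\alpha_s$.

\begin{lem}[Moments of the charges]\label{Lmom}
We have $\E'\psi_k^2\leq vA_k$, $\E'\psi_k^4\leq CA_k^2$ and
\begin{equation}\label{third}
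|\E'\psi_k^3|\leq C\sum_{j<k}\big[a_{jk}^2(A_j+A_k)+a_{jk}^3\big].
\end{equation}
Moreover, for $k<l$,
\begin{equation}\label{pair}
\E'q_kq_l\leq-v^2a_{kl}+v^3\sum_{j<k}a_{jk}a_{jl}+Ca_{kl}(A_k+A_l).
\end{equation}
\end{lem}

\begin{proof}
By (\ref{condvar}), $\E'\xi_j^2=v-v^2\E'\psi_j^2\leq v$. Orthogonality of martingale increments then gives $\E'(\psi_k^j)^2\leq vA_k$ for all $j<k$. The increments are bounded by $2\bar ea_{jk}$, so by Azuma's inequality $|\psi_k|$ exceeds $t$ with probability at most $2\exp(-t^2/(8\bar e^2A_k))$. This gives the bound on the fourth moment.

For the third moment we have
\[
\E'\psi_k^3=\sum_{j<k}\Big(3a_{jk}^2\,\E'[\psi_k^{j-1}\chi_{jk}\xi_j^2]+a_{jk}^3\,\E'[\chi_{jk}\xi_j^3]\Big).
\]
In the first term we may replace $\xi_j^2$ by (\ref{condvar}). Since $\E'\psi_k^{j-1}=0$ and $1-\chi_{jk}\leq4\bar e|\psi_k^{j-1}|$,
\[
\big|\E'[\psi_k^{j-1}\chi_{jk}\xi_j^2]\big|\leq v\,\big|\E'[\psi_k^{j-1}(1-\chi_{jk})]\big|+C\,\E'|\psi_k^{j-1}\psi_j|\leq C(A_j+A_k).
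\]
This proves (\ref{third}).

Finally, $q_k=\xi_k-v\sum_{j<k}\chi_{jk}a_{jk}\xi_j$, and orthogonality gives the exact formula
\[
\E'q_kq_l=-va_{kl}\,\E'[\chi_{kl}\xi_k^2]+v^2\sum_{j<k}a_{jk}a_{jl}\,\E'[\chi_{jk}\chi_{jl}\xi_j^2].
\]
The expectations in the sum are at most $v$. By Chebyshev's inequality $\chi_{kl}=0$ with probability at most $CA_l$, so $\E'[\chi_{kl}\xi_k^2]\geq v-C(A_k+A_l)$. This proves (\ref{pair}).
\end{proof}

\begin{cor}[Free energy of the screened configurations]\label{Ccl}
For fixed $\boldsymbol\rho$ and $d$,
\begin{equation}
\limsup_{N\to\infty}\frac{\E[\ln(N!\,\nu)+U]}{\Omega}\leq\sum_s\rho_s(\ln\rho_s-1)-\frac{\kappa^3}{12\pi}+C\rho^2(d^3+|\ln\rho|).
\end{equation}
\end{cor}

\begin{proof}
The density $\nu$ is the product of the density of the positions and the probabilities (\ref{choice}). By Lemma \ref{Lpos} (i), the first factor and $N!$ together contribute at most $N(\ln\rho-1+2\eta)+o(N)$ to $\ln(N!\,\nu)$.

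For $|t|\leq1/2$ we have $(1-t)\ln(1-t)=-t+t^2/2+t^3/6+O(t^4)$. The choice of $s_k$ therefore contributes
\[
\E'\ln[\alpha_{s_k}(1-q_k\psi_k)]=\sum_s\alpha_s\ln\alpha_s+\frac v2\E'\psi_k^2+\frac{v_3}6\E'\psi_k^3+O(\E'\psi_k^4).
\]
We apply Lemma \ref{Lmom} and note that $\sum_{j<k}b_{jk}(A_j+A_k)\leq\sum_kB_k^2$. The result is
\begin{multline}\label{total}
\E[\ln(N!\,\nu)+U]\leq N\sum_s\alpha_s(\ln\rho_s-1)+2\eta N+o(N)\\
+\E\Big[\frac{v^2}2\sum_{j<k}a_{jk}^2+v^3\sum_{j<k<l}\frac{a_{jk}a_{jl}}{r_{kl}}-v^2\sum_{j<k}b_{jk}\Big]
+C\,\E\Big[\sum_kB_k^2+\sum_{j<k}a_{jk}^3\Big].
\end{multline}

To evaluate the first bracket we use $v(N-j+1)/\Omega=\kappa_j^2/4\pi$ and the integrals
\begin{gather*}
\int Y_j^2=\frac{2\pi}{\kappa_j},\qquad
\Big(\frac{\kappa_j^2}{4\pi}\Big)^2\iint\frac{Y_j(x)Y_j(y)}{|x-y|}dx\,dy=\frac{\kappa_j}2,\\
\int_{|x|\geq d}\frac{Y_j(x)}{|x|}dx=\frac{4\pi}{\kappa_j}\exp(-\kappa_jd).
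\end{gather*}
By Lemma \ref{Lpos} (i), each of the two positive terms has expectation at most $(1-\eta)^{-3}(v/4)\sum_j\kappa_j$, and $N^{-1}\sum_j\kappa_j\to2\kappa/3$. For the negative term, Lemma \ref{Lpos} (ii) and Fatou's lemma give
\[
\liminf_{N\to\infty}\frac{v^2}N\,\E\sum_{j<k}b_{jk}\geq(1-6\eta)\exp(-\kappa d)\,\frac{2v\kappa}3 .
\]
In the limit, the first bracket in (\ref{total}) thus contributes at most $-v\kappa/3+C\rho d^3$ per particle.

For the second bracket we use Lemma \ref{Lpos} (i) once more. Since $\kappa_{\min\{j,k\}}\geq\kappa_j$ and $\sum_j\kappa_j^{-1}\leq2N/\kappa$,
\[
\E B_k^2\leq C\Big(\frac1\Omega\sum_j\frac1{\kappa_j}\Big)^2+C\rho\int_{|x|\geq d}\frac{dx}{|x|^4}\leq C\frac{\rho^2}{\kappa^2}+C\rho\leq C\rho .
\]
Similarly,
\[
\E\sum_{j<k}a_{jk}^3\leq C\rho\sum_j\int_{|x|\geq1}Y_j^3\leq C\rho\sum_j(1+|\ln\kappa_j|)\leq CN\rho|\ln\rho| .
\]
We divide (\ref{total}) by $\Omega$ and use $\rho v\kappa/3=\kappa^3/12\pi$.
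\end{proof}

\section{Semiclassics}

We now compare the quantum system with the classical ones of Sections 2 and 4. Let $\Xi_\Lambda^\eps$ be the partition function of $H+\eps\sum_{i<j}q_iq_jw_\kappa(x_i-x_j)$, where $\kappa=\kappa(\mathbf z)$. Neutrality is not assumed in this section.

\begin{thm}[Classical bounds for the quantum pressure]\label{Tsc}
\ \\
(i) Let $d\geq1$, and let $\Lambda'\subset\Lambda$ have distance at least $d$ from $\partial\Lambda$. Let $\nu$ be a bounded probability density for the positions in $\Lambda'$ and the species of $N$ particles, supported where all mutual distances are at least $d$. Then, for every $\boldsymbol\mu$,
\begin{equation}\label{sclow}
\ln\Xi_\Lambda\geq-\E_\nu\Big[\ln(N!\,\nu)+U-\sum_i\ln z_{s_i}\Big]-CN\exp(-cd^2).
\end{equation}
(ii) Let $0<\delta<1/5$. For $z$ sufficiently small, $|\eps|\leq\eps_0$ and all $\Lambda$,
\begin{equation}\label{scup}
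\ln\Xi^\eps_\Lambda\leq\ln\E_\phi\exp F+Cz^{2-5\delta}|\Lambda| .
\end{equation}
\end{thm}

\subsection{Lower bound}

Let $u_s^0$ be the positive normalized Gaussian with momentum distribution $W_s^0(p):=|\hat u_s^0(p)|^2=\lambda_s^3\exp(-p^2/2m_s)$. By a smooth cutoff we obtain a normalized radial function $u_s$, supported in $|x|<d/2$, with
\begin{equation}\label{cut}
\|u_s\|_1\leq C,\qquad\|u_s-u_s^0\|_{H^1}\leq C\exp(-cd^2).
\end{equation}
Put $W_s=|\hat u_s|^2$. For a list $y=(x_i,s_i,\sigma_i)_{i\leq N}$ of positions, species and spins, define the coherent state
\[
\Psi_y=\prod_{i=1}^Na^*_{s_i,\sigma_i}\big(u_{s_i}(\cdot-x_i)\big)|0\rangle ,
\]
where the $a^*$ are creation operators. Call $y$ {\it admissible} if the $x_i$ are in $\Lambda'$ and have mutual distances at least $d$. The orbitals then have disjoint supports in $\Lambda$. Hence $\Psi_y$ is normalized, there are no exchange terms, and Newton's theorem gives
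\begin{equation}\label{newton}
(\Psi_y,H\Psi_y)=U(y)+\sum_i\int\frac{p^2}{2m_{s_i}}W_{s_i}(p)\frac{dp}{(2\pi)^3}.
\end{equation}

Let $dy$ include the sums over species and spins, and put $\nu'=\nu/\prod_ig_{s_i}$. We define
\[
\Gamma=\int\nu'(y)|\Psi_y\rangle\langle\Psi_y|\,dy,\qquad R=\frac1{N!}\int|\Psi_y\rangle\langle\Psi_y|\,dy,
\]
both integrals being over the admissible $y$. The map that sends a density on the admissible lists to the corresponding mixture of the $\Psi_y$ is completely positive and preserves the trace. Such maps do not increase relative entropy \cite{Lin}, and therefore
\begin{equation}\label{BLineq}
\tr\Gamma\ln\Gamma\leq\E_\nu\ln(N!\,\nu')+\tr\Gamma\ln R .
\end{equation}
This inequality takes the place of the one-body Berezin-Lieb inequality used in \cite{HY}. Note that $\Gamma$ has finite entropy, because it has finite kinetic energy in $\Lambda$.

If the integral defining $R$ is extended to all lists with $x_i\in\R^3$, one obtains the operator $\prod_iW_{s_i}(p_i)$ on the $N$-particle space. This operator therefore dominates $R$, and the operator monotonicity of the logarithm gives
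\begin{equation}\label{lnR}
\tr\Gamma\ln R\leq\E_\nu\sum_i\int W_{s_i}\ln W_{s_i}\,\frac{dp}{(2\pi)^3}.
\end{equation}
The Gibbs variational principle states that $-\ln\Xi_\Lambda\leq\tr\Gamma(H-\sum_s\mu_sN_s+\ln\Gamma)$. Combining it with (\ref{newton})--(\ref{lnR}) we get
\[
-\ln\Xi_\Lambda\leq\E_\nu\Big[\ln(N!\,\nu)+U+\sum_i\Big(\int W_{s_i}\ln\frac{W_{s_i}}{W^0_{s_i}}\frac{dp}{(2\pi)^3}-\ln z_{s_i}\Big)\Big].
\]
Finally, $W\ln(W/W^0)\leq(W-W^0)_+(1+\ln_+(W/W^0))$, and $W_s\leq C$ by (\ref{cut}). The last integral is thus at most
\[
C\int(1+p^2)|W_s-W_s^0|\,dp\leq C\|u_s-u_s^0\|_{H^1}\leq C\exp(-cd^2).
\]
This proves (\ref{sclow}).

\subsection{Upper bound}

With $\bar m=\max_sm_s$, we use Lemma \ref{Lsing} for
\[
K^2=8\bar m|\ln z|,\qquad\ell=z^{-\delta}.
\]
We take $\theta$ independent of $z$ and so small that $8\theta\leq1/(4\bar m)$ and $64C_1\bar m\theta\leq\delta$. Then
\begin{equation}\label{omega}
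\omega:=\exp(8\zeta)\leq Cz^{-\delta}.
\end{equation}
We have $t_s(p)\geq p^2/4m_s$ for all $p$, and $t_s(p)\geq p^2/2m_s-Czp^2$ for $|p|\leq K$ by (\ref{Sprop}). Since $\int_{|p|>K}\exp(-p^2/4m_s)dp\leq Cz$, the modified activities satisfy
\begin{equation}\label{zprime}
z_s':=g_s\exp(\mu_s)\int\exp(-t_s(p))\frac{dp}{(2\pi)^3}=z_s(1+O(z)).
\end{equation}

Consider a sector with fixed particle numbers, and put
\[
\mathcal W=\sum_{i<j}q_iq_jV_\eps(x_i-x_j)-\zeta M,\qquad \mathcal B=\mathcal W+\beta\sum_i{\rm dist}(x_i,\Lambda)^2,\qquad\mathcal A=\sum_it_{s_i}(p_i),
\]
with an auxiliary parameter $\beta>0$. The function $\mathcal W$ is bounded, and each $t_s$ is a positive multiple of $p^2$ plus a bounded function. By Lemma \ref{Lsing} and the min-max principle, the trace over the sector increases if the Hamiltonian is replaced by $\mathcal A+\mathcal B$ on the whole space. We apply the Golden-Thompson inequality \cite{Si},
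\[
\tr\exp(-\mathcal A-\mathcal B)\leq\tr\big[\exp(-\mathcal B/2)\exp(-\mathcal A)\exp(-\mathcal B/2)\big],
\]
and let $\beta\to\infty$. If $k_s(x-y)$ is the kernel of $\exp(\mu_s-t_s(p))$, this gives
\begin{equation}\label{GT}
\Xi_\Lambda^\eps\leq\sum_{(N_s)}\sum_{\rm spins}\int_{\Lambda^N}\exp(-\mathcal W)\prod_s\frac{\Delta_s}{N_s!}\,dx .
\end{equation}
Here $N=\sum_sN_s$, and $\Delta_s$ is the determinant (for fermions) or the permanent (for bosons) of the matrix $k_s(x_i-x_j)\delta_{\sigma_i\sigma_j}$ formed with the particles of species $s$.

For fermions, Hadamard's inequality gives $0\leq\Delta_s\leq k_s(0)^{N_s}$. The bosons have positive charge, so their $k_s$ are ordinary heat kernels. We expand their permanents as sums over permutations, in which all terms are nonnegative. In each term we call the fermions and the fixed points of the permutations {\it single} particles. The other particles belong to cycles of length at least two. Let $N^{\rm cyc}$ be their number.

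Next we localize $M$. Consider the eight tilings of $\R^3$ by cubes of side $2(\ell+2)$ that arise from one of them by the shifts in $\{0,\ell+2\}^3$. Two points at a distance less than $\ell+2$ lie in a common cube of at least one tiling. Thus $M\leq\sum_{b=1}^8M_b$, where $M_b$ counts the particles that share their cube of the $b$-th tiling with another particle. By convexity,
\[
\exp(\zeta M)\leq\frac18\sum_{b=1}^8\omega^{M_b}.
\]
It suffices to estimate (\ref{GT}) with $\exp(\zeta M)$ replaced by $\omega^{M_b}$ for one $b$. Adding a particle increases $M_b$ by at most $2$. Hence $M_b\leq M_b'+2N^{\rm cyc}$, where $M_b'$ is computed from the single particles alone.

After these replacements we insert (\ref{SG}). The sums converge absolutely for small $z$, and for fixed $\phi$ they factorize into one factor for the cycles and one for the single particles in each cube. By the exponential formula for the cycles of a permutation, the first factor has modulus at most
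\begin{equation}\label{cycles}
\exp\Big(|\Lambda|\sum_{s\ {\rm bosonic}}\frac{g_s}{\lambda_s^3}\sum_{m\geq2}\frac{(C\omega^2\exp\mu_s)^m}{m^{5/2}}\Big)\leq\exp(Cz^2\omega^4|\Lambda|).
\end{equation}
The factor belonging to a cube $Q$ is
\[
1+y_Q+\sum_{m\geq2}\frac{(\omega y_Q)^m}{m!},\qquad y_Q=\sum_sz_s'\int_{Q\cap\Lambda}\wick{\exp({\rm i}e_s\phi(x))}\,dx .
\]
We have $|y_Q|\leq Cz|Q\cap\Lambda|$, and so $\omega|y_Q|\leq Cz^{1-4\delta}\leq1$. The modulus of this factor is therefore at most $\exp({\rm Re}\,y_Q+C\omega^2|y_Q|^2)$. By (\ref{zprime}) and (\ref{omega}),
\[
\sum_Q{\rm Re}\,y_Q\leq F(\phi)+Cz^2|\Lambda|,\qquad\omega^2\sum_Q|y_Q|^2\leq Cz^{2-5\delta}|\Lambda| .
\]
Together with (\ref{cycles}) this proves (\ref{scup}), and the proof of Theorem \ref{Tsc} is complete.

\section{Proof of the limit theorems}

\subsection{Upper bound}

We may assume $\delta<1$. Lemma \ref{LSG} and Theorem \ref{Tsc} (ii), with $\delta/5$ in place of $\delta$, give
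\begin{equation}\label{upper}
\frac{\ln\Xi^\eps_\Lambda}{|\Lambda|}\leq z+\frac{\kappa(\mathbf z)^3}{12\pi}+\eps\frac{\kappa(\mathbf z)^3}{8\pi}I(w)+C(\eps^2z^{3/2}+z^{2-\delta})
\end{equation}
for all $\Lambda$ and all small $\mathbf z$, neutral or not. The case $\eps=0$ is the upper bound in (\ref{mainP}). Choosing $\boldsymbol\mu$ in (\ref{legendre}) such that $\mathbf z=\boldsymbol\rho$, we obtain the lower bound in (\ref{mainf}).

\subsection{Lower bound}

Let $\boldsymbol\rho$ be neutral and $\rho$ small. We take $d=(|\ln\rho|/c)^{1/2}$, with $c$ as in (\ref{sclow}), so that $\exp(-cd^2)=\rho$ and the assumptions of Section 4 hold. Let $N$ be the integer part of $\rho(L-2d)^3$, and let $\Lambda'$ be the cube of volume $N/\rho$ concentric with $\Lambda$.

We apply Theorem \ref{Tsc} (i) to the density $\nu$ of Section 4. The expected number of particles of species $s$ is $\alpha_sN$, so Corollary \ref{Ccl} gives
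\begin{equation}\label{lower}
\liminf_{L\to\infty}\frac{\ln\Xi_\Lambda}{|\Lambda|}\geq\sum_s\rho_s\Big(1+\ln\frac{z_s}{\rho_s}\Big)+\frac{\kappa(\boldsymbol\rho)^3}{12\pi}-C\rho^2|\ln\rho|^{3/2}
\end{equation}
for every $\boldsymbol\mu$. Inserted into (\ref{legendre}), this is the upper bound in (\ref{mainf}). If $\mathbf z$ is neutral we may take $\boldsymbol\rho=\mathbf z$, and obtain the lower bound in (\ref{mainP}). Theorem \ref{main} is proved.

\subsection{Expectation values}

Let $\mathbf z$ be neutral and $\kappa=\kappa(\mathbf z)$. For an observable $\mathcal O$, let $\Xi_\Lambda[\eps\mathcal O]$ be the partition function of $H+\eps\mathcal O$. The Peierls-Bogoliubov inequality says that
\begin{equation}\label{PB}
-\eps\langle\mathcal O\rangle_\Lambda\leq\ln\Xi_\Lambda[\eps\mathcal O]-\ln\Xi_\Lambda .
\end{equation}
We estimate the first term on the right by (\ref{upper}) and the second by (\ref{lower}) with $\boldsymbol\rho=\mathbf z$. Three choices of $\mathcal O$ are needed.

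For $\mathcal O=N_s$ the perturbation replaces $z_s$ by $z_s\exp(-\eps)$. The right side of (\ref{PB}), divided by $|\Lambda|$, is in the limit at most
\[
-\eps z_s+C(\eps^2z+|\eps|z^{3/2}+z^{2-\delta}).
\]
The two choices $\eps=\pm z^{1/2}$ give (\ref{dens}).

For $\mathcal O=U$ the perturbation multiplies all charges, and hence $\kappa$, by $(1+\eps)^{1/2}$. Since the constants are locally uniform in the charges, the corresponding bound is
\[
\eps\kappa^3/8\pi+C(\eps^2z^{3/2}+z^{2-\delta}).
\]
The choices $\eps=\pm z^{1/4}$ give (\ref{energy}).

For $\mathcal O=\sum_{i<j}q_iq_jw_\kappa(x_i-x_j)$ we use (\ref{upper}) as it stands, again with $\eps=\pm z^{1/4}$. Up to terms that vanish as $L\to\infty$ we find
\[
|\Lambda|^{-1}\langle\mathcal O\rangle_\Lambda=-\frac{\kappa^3}{8\pi}I(w)+O(z^{7/4-\delta}).
\]
Division by $\kappa^3/8\pi=\frac12\kappa\sum_se_s^2z_s$ gives (\ref{corr}). This completes the proof of Theorem \ref{cloud}.

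\section{Conclusions}

By enclosing the quantum pressure between two classical expressions we have derived the Debye-H\"uckel term for real matter at any fixed temperature. It appears in the free energy as a function of the densities, in the pressure as a function of the activities, and in the Coulomb energy. The convergence (\ref{corr}) concerns distances comparable to the Debye length, and does not conflict with the algebraic tails that are expected at much larger distances \cite{BM}.

We have not identified the terms of order $\rho^2\ln\rho$ and $\rho^2$; bound states first enter in the latter. Nor have we proved the differentiated form $P=T(\rho-\kappa^3/24\pi+\cdots)$ of the law, for which the accuracy of (\ref{dens}) is just insufficient. The corresponding correlation term for the degenerate electron gas, which would continue the expansion in \cite{Se}, also lies outside the present method.

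\end{document}
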